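\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\gr}{\pi^{\mathrm{gr}}}
\newcommand{\base}{\pi^{\mathrm{base}}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{Efficient Dimension-Free Reinforcement Learning \\ in Norm-Bounded Linear MDPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
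We study online reinforcement learning in linear MDPs with finitely many actions, where the parameters have bounded norm but the dimension is huge or infinite.
We give a polynomial-time algorithm whose regret over $T$ episodes grows as $T^{3/4}$ up to logarithmic factors, a rate that is optimal already at horizon one.
For $\ell_1$-bounded MDPs, which include sparse linear MDPs, the bound is polylogarithmic in the dimension.
For kernel MDPs it holds for every bounded kernel, with no dependence on information gain or eigenvalue decay.
\end{abstract}

\section{Introduction}

Linear Markov decision processes (MDPs) are among the few models with large state spaces in which reinforcement learning is both statistically and computationally tractable \cite{JYWJ}.
The learner knows a feature map over state-action pairs, and the rewards and transitions are unknown linear functions of the features.
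The standard guarantees are polynomial in the number of features $d$.

This is a serious restriction, since the usual way to make a linear model accurate is to add features.
In supervised learning, a bound on the norm of the predictor can take the place of the dimension, which is the basis of both the Lasso and kernel methods.
The same is true in contextual bandits with few actions, where the dimension-free regret rate is $T^{3/4}$ \cite{AL,FR}.
Here we ask whether that rate can be attained, efficiently, in MDPs.

The difficulty is exploration.
Efficient algorithms typically reward feature vectors that are far from those seen so far.
In high dimension, every new feature vector may be nearly orthogonal to all previous ones, and such bonuses never decay.
Accordingly, regret bounds for general kernel MDPs scale with the information gain of the kernel \cite{YJWWJ,Vakili}, and say little about Mat\'ern or neural tangent kernels on high-dimensional states.

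Golowich, Moitra and Rohatgi \cite{GMR} overcame this difficulty for $\ell_1$-bounded linear MDPs.
They gave a polynomial-time algorithm that finds an $\varepsilon$-optimal policy from a number of episodes that is polylogarithmic in $d$.
However, this number is a high-degree polynomial in $1/\varepsilon$, and the reward lost during exploration is not controlled.

We give a polynomial-time algorithm with $\widetilde O(T^{3/4})$ regret, and hence $\widetilde O(\varepsilon^{-4})$ sample complexity.
Both exponents are optimal.
The algorithm handles features bounded in $\ell_p$ for any $p\ge2$, so one analysis covers kernel MDPs ($p=2$) and $\ell_1$-bounded MDPs ($p\approx\log d$).
Its dependence on the number of actions, the horizon and the norm bound is polynomial, and we do not claim that this dependence is tight.

The natural optimistic bonus of a policy is a norm of its mean feature vector.
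Maximizing it is a nonconvex problem, and the coordinate-wise relaxation of \cite{DHK} loses a factor of $\sqrt d$.
We instead \emph{learn} a pointwise bonus.
A few online convex learners assign each state-action pair a level $j$, which indicates that its successor states are under-explored by a factor of about $2^j$.
The key fact is that in a norm-bounded MDP the next state reveals little about the preceding state-action pair, whatever the dimension.
This keeps the expected bonus small, and lets us maintain the same coverage constant at every layer.

\paragraph{Related work.}
Sparse linear MDPs were introduced in \cite{HLSW}, which shows that linear regret is unavoidable in high dimension when the number of actions grows with $d$.
With few actions, polynomial sample complexity follows from low Bellman rank \cite{JKALS}, and in the $\ell_1$-bounded case from coverability \cite{XFBJK}.
These algorithms are computationally inefficient.
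The efficient algorithm of \cite{GMR} is the closest to ours, and we compare the two in Section~\ref{sec:alg}.

Regret bounds for kernel MDPs appear in \cite{YJWWJ,VO}, and Vakili \cite{Vakili} posed the problem of obtaining no-regret and order-optimal algorithms.
Recently, Hu and Simchi-Levi \cite{HS} studied the minimax regret for Sobolev kernels.
These works use the spectrum or smoothness of the kernel and allow continuous actions.
We require finitely many actions and i.i.d.\ initial states, and only assume that the kernel is bounded.
Long and Han \cite{LH} show that the curse of dimensionality is unavoidable for high-dimensional action sets, and also for finite action sets if only the reward is norm-bounded.

Several of our components are borrowed.
Truncating the comparator, so that errors do not compound across layers, follows \cite{MFR,GMR}.
Our planner adapts the primal-dual method of \cite{GNOP}, with exponential weights at each state as in \cite{EKM}.
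We explore actions by inverse gap weighting \cite{AL,FR}, and sum Bellman errors with the potential argument of \cite{XFBJK}.
The Gaussian averaging in Lemma~\ref{lem:posterior} is a classical device from the theory of Grothendieck's inequality \cite{Pisier}.
Finally, the use of learned tests to mark poorly covered points is similar in spirit to learning with abstention under distribution shift \cite{GKKM}.

\section{Problem Setup}

We consider an MDP with a standard Borel state space $\cS$, $A\ge2$ actions and horizon $H$.
In episode $i=1,\dots,T$:
\begin{enumerate}[nosep,label=(\arabic*)]
\item The learner chooses a policy $\pi_i$, which may be randomized and history-dependent;
\item The state $s_1$ is drawn from a fixed unknown distribution;
\item At each layer $h=1,\dots,H$, the learner plays $a_h\in[A]$ and observes a reward $R_h\in[0,1/H]$ with mean $r_h(s_h,a_h)$. If $h<H$, it then observes $s_{h+1}\sim P_h(\cdot\mid s_h,a_h)$.
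\end{enumerate}
Let $V^\pi\in[0,1]$ be the expected total reward of $\pi$, and let $\pi^\star$ be an optimal Markov policy, with value $V^\star$.
We wish to bound
\[
\mathrm{regret}_T=\sum_{i=1}^T\big(V^\star-V^{\pi_i}\big).
\]
Fix $2\le p<\infty$ and $q$ with $1/p+1/q=1$.
The learner knows feature maps $\phi_h:\cS\times[A]\to\mathbb R^d$ and a number $B\ge1$.
For $p=2$ we allow $d=\infty$.
Write $P_hf(s,a)=\int f\,dP_h(\cdot\mid s,a)$.
Our assumptions are:
\begin{itemize}[leftmargin=*,nosep]
\item \textbf{Bounded features:} $\|\phi_h(s,a)\|_p\le1$ for all $h,s,a$;
\item \textbf{Linear rewards:} $r_h=\ip{\phi_h}{\theta}$ for some $\|\theta\|_q\le B$;
\item \textbf{Linear transitions:} for every measurable $f:\cS\to[-1,1]$, we have $P_hf=\ip{\phi_h}{\theta}$ for some $\|\theta\|_q\le B$.
\end{itemize}

\medskip
The case $p=2$ is that of \emph{kernel MDPs}, with any kernel that is at most $1$ on the diagonal and has a separable RKHS.
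In \emph{$\ell_1$-bounded MDPs} the bounds are $\|\phi_h\|_\infty\le1$ and $\|\theta\|_1\le B$.
Dividing the features by $e$ brings them into our setting, with $p=\max\{2,\ln d\}$ and norm bound $eB$.
This includes the $k$-sparse linear MDPs of \cite{GMR}, with $B=\mathrm{poly}(k)$.

We also assume that each of layers $1$ and $2$ has a single state, at which all actions are identical and $\pi^\star$ plays action $1$, and that $H\ge3$.
This is without loss of generality.
We may prepend two such layers, with zero reward and a fixed unit feature vector, and rescale the rewards by $H/(H+2)\ge1/3$.

\section{Algorithm and main result}\label{sec:alg}

We first describe the building blocks, and then state the algorithm and its guarantee.

\subsection{Preliminaries: covers, gaps and data norms}

The algorithm runs in epochs, indexed by a parameter $K$ that doubles each time.
Given $\delta\in(0,1)$, set
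\[
\iota=\lceil\log_2(10HT/\delta)\rceil,\qquad \kappa=2B\sqrt p,\qquad D=6\iota A^2\kappa .
\]
Let $C$ be the absolute constant of Lemma~\ref{lem:critic}. In the epoch with parameter $K$, set
\begin{gather*}
\gamma=\sqrt{6\iota p/K},\qquad \zeta=200\,\iota HB^2D\gamma,\qquad \Delta=4C\iota A\kappa H^2\zeta,\\
J=\lfloor\log_2(A\kappa/\zeta)\rfloor,\qquad L=2^J,\qquad \tau=J\zeta/\kappa .
\end{gather*}
The first $K$ is the least power of two for which $\zeta\le1$. In every epoch we therefore have
\begin{equation}\label{eq:params}
J\ge1,\qquad A\kappa/2<L\zeta\le A\kappa,\qquad L\le1/\gamma\le\sqrt K .
\end{equation}

\paragraph{Stopping policies and covers.}
A \emph{stopping policy} is a Markov policy with $\sum_a\pi_h(a\mid s)\le1$.
With the remaining probability it stops and collects nothing more.
A \emph{truncation} of $\pi^\star$ is a stopping policy that acts as $\pi^\star$ until it stops.
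We write $\xi^\pi_h$ for the sub-probability law of $s_h$ on arrival at layer $h$, and $\mu^\pi_h$ for that of $(s_h,a_h)$.

In each epoch the algorithm builds lists $\Pi_1,\dots,\Pi_H$, each consisting of $K^2$ policies that it has played.
Let $\rho_h=\avg_{\pi\in\Pi_h}\mu^\pi_h$, where $\avg$ denotes the uniform average.
To \emph{sample from $\rho_h$} means to play the uniform mixture of $\Pi_h$ and record the transition $(s,a,s')$ at layer $h$.
We write $\E_{\rho_h}$ for the corresponding expectation.
A stopping policy $\pi$ is \emph{covered at layer $h$} if $\mu^\pi_h$ has a density $w$ with respect to $\rho_h$ and $\E_{\rho_h}w^2\le D^2$.

\paragraph{The critic.}
Episodes are grouped into \emph{rounds} of at most three episodes.
Before round $t$ we run fitted $Q$-iteration on all past episodes.
Set $\hat V_{t,H+1}=0$.
For $h=H,\dots,1$, let $\hat\theta_{t,h}$ minimize
\[
\sum_{\text{past episodes}}\big(\ip{\phi_h(s_h,a_h)}{\theta}-R_h-\hat V_{t,h+1}(s_{h+1})\big)^2
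\]
over $\|\theta\|_q\le2B$, up to an additive error of $1$.
Let $\hat Q_{t,h}$ be $\ip{\phi_h}{\hat\theta_{t,h}}$ clipped to $[0,(H-h+1)/H]$, and let $\hat V_{t,h}(s)=\max_a\hat Q_{t,h}(s,a)$.
The greedy policy $\gr_t$ breaks ties toward the smallest action.
Define the gaps and the cost of a policy by
\[
c_{t,h}(s,a)=\hat V_{t,h}(s)-\hat Q_{t,h}(s,a)\in[0,1],\qquad \cost_t(\pi)=\sum_h\int c_{t,h}\,d\mu_h^\pi .
\]

\paragraph{Data norms.}
Let $\hat\E_k$ be the empirical average over $K^2$ samples from $\rho_k$.
For a vector $v$, and a matrix $G$ with columns $G_i$, define
\[
|v|_k^2=\hat\E_k\ip{\phi_k}{v}^2+\gamma^2\|v\|_q^2,\qquad
|G|_k^2=\Big(\sum_i\big(\hat\E_k\ip{\phi_k}{G_i}^2\big)^{q/2}\Big)^{2/q}+\gamma^2\|G\|_q^2 .
\]
The $\ell_p$ and $\ell_q$ norms of matrices are always entrywise.
The definitions and H\"older's inequality give
\begin{equation}\label{eq:norms}
\|v\|_q\le|v|_k/\gamma,\qquad |Gx|_k\le|G|_k\|x\|_p,\qquad |vu^\top|_k=|v|_k\|u\|_q .
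\end{equation}
We write $\mathrm{FTRL}(|\cdot|,R,M,n)$ for $n$ steps of follow-the-regularized-leader.
Given gradients $\hat g_1,\dots,\hat g_{i-1}$, it outputs any $x_i$ with $|x_i|\le R$ and $|x_i-x_i^\circ|\le R/\sqrt n$, where
\[
x_i^\circ=\argmax_{|x|\le R}\Big\{\eta\sum_{i'<i}\ip{\hat g_{i'}}{x}-\tfrac12|x|^2\Big\},\qquad \eta=\frac{R}{M\sqrt{pn}} .
\]

\subsection{Algorithm}

Algorithm~\ref{alg:main} builds the lists one layer at a time.
Stage $h$ builds $\Pi_{h+1}$ in two passes.
The first pass learns to reach the states of layer $h+1$, and the second explores the actions there.

\begin{algorithm}[ht]
\caption{Exploration with learned levels}\label{alg:main}
\begin{algorithmic}[1]
\For{each epoch $K$, until $T$ episodes have been played}
\State \textbf{play} $\gr_t$ for $K^2$ rounds, and let $\Pi_1=\Pi_2$ be the list of these policies.
\For{stage $h=2,\dots,H-1$}
\State \textbf{sample} $K^2$ times from $\rho_{h-1}$ to define $|\cdot|_{h-1}$.
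\State \textbf{start} the planner, and matrix learners $\mathrm{FTRL}(|\cdot|_{h-1},BD,2A/\gamma,K^2)$ for $j=0,\dots,J-1$.
\For{block $b=1,\dots,K$}\Comment{first pass}
\For{each of $K$ rounds $t$}
\State let $G_{t,j}$ be the iterate of learner $j$, and define $\lev_t$ by \eqref{eq:lev}.
\State \textbf{play} $\gr_t$, \textbf{play} $\tilde\pi_t$, and \textbf{sample} from $\rho_{h-1}$.
\State \textbf{update} each learner $j$ with a supergradient of \eqref{eq:payoff} at $G_{t,j}$.
\EndFor
\State \textbf{update} the planner (Algorithm~\ref{alg:plan}) with the rewards \eqref{eq:reward}.
\EndFor
\For{each of $K^2$ rounds $t'$}\Comment{second pass}
\State \textbf{play} $\gr_{t'}$, $\base$ and $\pi'_{t'}$.
\EndFor
\State \textbf{set} $\Pi_{h+1}$ to the list of the policies $\pi'_{t'}$.
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

Each sample drawn for a data norm or by the planner forms a round of its own.
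These rounds are not counted as part of a block or a pass.

\paragraph{The first pass.}
In block $b$ the planner supplies a stopping policy $\pi^b$ for layers $1,\dots,h$.
The policy $\tilde\pi_t$ follows $\pi^b$, and switches to $\gr_t$ when $\pi^b$ stops or after layer $h$.
The \emph{level} of a pair at layer $h$ is
\begin{equation}\label{eq:lev}
\lev_t(s,a)=\min\{j<J:\ |G_{t,j}\phi_h(s,a)|_{h-1}\le\tau\},
\end{equation}
or $J$ if there is no such $j$.
Let $(s,a,s')$ be the sample from $\rho_{h-1}$ in round $t$, and let $(\tilde s,\tilde a)$ be the pair visited by $\tilde\pi_t$ at layer $h$.
Learner $j$ receives the concave payoff
\begin{equation}\label{eq:payoff}
G\mapsto\sum_{a'}\ind{\lev_t(s',a')=j}\ip{\phi_{h-1}(s,a)}{G\phi_h(s',a')}-2^j\,\ind{\lev_t(\tilde s,\tilde a)>j}\,|G\phi_h(\tilde s,\tilde a)|_{h-1}.
\end{equation}
The planner is rewarded for high levels and charged for gaps. For $k\le h$, its reward is
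\begin{equation}\label{eq:reward}
y^b_k(s,a)=\avg_{t\in\text{block }b}\Big[\ind{k=h}\frac{2^{\lev_t(s,a)}}{L}-\frac{\zeta}{\Delta}c_{t,k}(s,a)\Big].
\end{equation}
Since $\Delta\ge H\zeta$, every partial sum of these rewards along a trajectory lies in $[-1,1]$.

\paragraph{The second pass.}
The policy $\base$ draws a round $t$ of the first pass uniformly and plays $\tilde\pi_t$.
The policy $\pi'_{t'}$ does the same through layer $h$, and computes $\ell=\lev_t(s_h,a_h)$.
At layer $h+1$ it draws a uniform action $a$, and plays it with probability
\begin{equation}\label{eq:igw}
\frac{2^\ell\Delta}{2^\ell\Delta+c_{t',h+1}(s_{h+1},a)} .
\end{equation}
Otherwise, and at all later layers, it follows $\gr_{t'}$.

\paragraph{The planner.}
For $\theta=(\theta_1,\dots,\theta_{h-1})$ and $v=(v_1,\dots,v_{h-1})$, with the convention $\theta_h=0$, define
\begin{gather*}
Q^b_k(s,a;\theta)=y^b_k(s,a)+\ip{\phi_k(s,a)}{\theta_k},\qquad V^b_k(s;\theta)=\sum_a\pi^b_k(a\mid s)\,Q^b_k(s,a;\theta),\\
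\cL^b(v,\theta)=V_1^b(s_1;\theta)+\sum_{k<h}\E_{\rho_k}\Big[\ip{\phi_k(s,a)}{v_k}\Big(V^b_{k+1}(s';\theta)-\ip{\phi_k(s,a)}{\theta_k}\Big)\Big].
\end{gather*}
The Lagrangian $\cL^b$ is affine in each argument.
The planner's policy is
\[
\pi^b_k(a\mid s)=\frac{W^b_k(s,a)}{1+\sum_{a'}W^b_k(s,a')},\qquad
W^b_k(s,a)=\exp\Big(\frac1B\sqrt{\frac{\ln(A+1)}{2K}}\sum_{b'<b}Q^{b'}_k(s,a;\theta^{b'})\Big).
\]

\begin{algorithm}[ht]
\caption{Planner update after block $b$}\label{alg:plan}
\begin{algorithmic}[1]
\State for each $k<h$, let $v_k^b$ be the iterate of a vector learner $\mathrm{FTRL}(|\cdot|_k,D,9B,K)$.
\State \textbf{sample} $K$ times from each $\rho_k$, $k<h$, and let $\theta^b$ minimize the empirical version of $\cL^b(v^b,\cdot)$ subject to $\max_k\|\theta_k\|_q\le B$.
\State \textbf{sample} $K$ more times from each $\rho_k$, $k<h$, and \textbf{update} learner $k$ with the resulting empirical version of $\nabla_{v_k}\cL^b(\cdot,\theta^b)$.
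\end{algorithmic}
\end{algorithm}

Our main result is the following (see proof in Appendix~\ref{app:main}).

\begin{theorem}\label{thm:main}
With probability at least $1-\delta$, Algorithm~\ref{alg:main} satisfies
\[
\mathrm{regret}_T\le\mathrm{poly}\big(A,B,H,p,\log(T/\delta)\big)\,T^{3/4}.
\]
Its running time is $\mathrm{poly}(T,A,B,H,p,d,\log(1/\delta))$.
For $p=2$ it accesses the features only through kernel evaluations, and its running time does not depend on $d$.
\end{theorem}

In particular, the uniform mixture of $\pi_1,\dots,\pi_T$ is $\varepsilon$-optimal for some $T=\widetilde O(\mathrm{poly}(A,B,H,p)/\varepsilon^4)$.
The next bound shows that neither exponent can be improved.
A Euclidean version goes back to \cite{AL}. We include a proof for all $p$ and i.i.d.\ states in Appendix~\ref{app:side}.

\begin{theorem}\label{thm:lower}
Let $p\in[2,\infty]$, $B\ge2$ and $T\ge B^2$.
There is a distribution over instances with $H=1$, $A=2$ and $d\le4B\sqrt T$, on which any policy computed from at most $T$ episodes has expected suboptimality at least $\sqrt B\,T^{-1/4}/28$.
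Consequently, the expected regret is at least $\sqrt B\,T^{3/4}/28$.
\end{theorem}

\paragraph{Efficient computation.}
We count arithmetic operations, elementary functions and feature or kernel evaluations at unit cost.
A critic is stored as $H$ vectors, and a level function as $J$ matrices.
Evaluating any of our policies at a state requires summing polynomially many such explicit terms.
The vector $\theta^b$ minimizes a linear function over $\ell_q$ balls, and has a closed form.
The critic and FTRL steps are convex programs in at most $d^2$ variables.
By strong convexity, an objective error of $R^2/(2pn)$ suffices for FTRL, so the ellipsoid method applies.

For $p=2$, let $\Sigma=\hat\E_k\phi_k\phi_k^\top+\gamma^2I$.
Then $|v|_k^2=v^\top\Sigma v$ and $|G|_k^2=\mathrm{Tr}(G^\top\Sigma G)$, so $x_i^\circ$ is a scalar multiple of $\Sigma^{-1}\sum_{i'<i}\hat g_{i'}$.
A subgradient of $G\mapsto|Gx|_k$ is $\Sigma Gxx^\top/|Gx|_k$, or zero if $Gx=0$.
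Thus every vector is a linear combination of the at most $TAH$ feature vectors of visited states, and every matrix is a combination of their outer products.
All operations, including the critic's regression, can be carried out with the Gram matrix.

\paragraph{Comparison with \cite{GMR}.}
Their algorithm fits an approximate transition model by convex programming, and uses it to build a cover for all policies, including poor ones.
Converting a sample complexity of $\varepsilon^{-c}$ to regret by explore-then-commit gives $T^{c/(c+1)}$.
Theorem~\ref{thm:lower} forces $c\ge4$, so even an optimal analysis along these lines would give $T^{4/5}$.
Our covers consist of policies that are near-optimal on average, and they only need to cover $\pi^\star$.
We note that random projections approximately embed the Euclidean case in the $\ell_1$ case, so some polynomial bound for kernels could plausibly be derived from their work.
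Our contribution is the optimal rate, for both regret and sample complexity.

\section{Analysis}\label{sec:analysis}

In this section we analyze a single stage, which contains the main idea, assuming that $\pi^\star$ has small cost.
We then outline how the stages yield the regret bound, and give the full argument in Appendix~\ref{app:main}.
Throughout the section we work on the event that Lemmas~\ref{lem:weights}--\ref{lem:planner} hold in all of their applications, and we use $J\le\iota$.
Both are justified in Appendix~\ref{app:prelim}.

\subsection{The next state reveals little about the previous one}

The following lemma is the reason that the dimension does not appear.
It bounds the gain from choosing a test function of $(s,a)$ after seeing $s'$.

\begin{lemma}\label{lem:posterior}
Let $\rho$ be any distribution on $\cS\times[A]$, and let $(s,a)\sim\rho$ and $s'\sim P_h(\cdot\mid s,a)$.
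\begin{enumerate}[nosep,label=(\alph*)]
\item If $\E_\rho w_i^2\le1$ for $i\in[n]$, and $i(\cdot):\cS\to[n]$ is measurable, then $\E\,w_{i(s')}(s,a)\le\kappa$.
\item If $v:\cS\to\ell_q$ is bounded and measurable, and $\E_\rho\ip{\phi_h}{v(z)}^2\le1$ for every $z\in\cS$, then $\E\ip{\phi_h(s,a)}{v(s')}\le\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi=(\psi_1,\dots,\psi_r)$ be an orthonormal basis for the span of the $w_i$ in $L_2(\rho)$, and let $m(s')=\E[\psi(s,a)\mid s']$.
By Cauchy--Schwarz, for a standard Gaussian vector $g\in\mathbb R^r$,
\[
\E\,w_{i(s')}(s,a)\le\E\|m(s')\|_2=\sqrt{\pi/2}\;\E_g\,\E|\ip{g}{m(s')}| .
\]
Fix $g$ and let $f(s')=\mathrm{sign}\ip{g}{m(s')}$. Linearity of the transitions gives
\[
\E|\ip{g}{m(s')}|=\E_\rho\big[\ip{g}{\psi}\,P_hf\big]\le B\|Z\|_p,\qquad\text{where } Z=\E_\rho\big[\ip{g}{\psi}\,\phi_h\big].
\]
Each coordinate $Z_l$ is a centered Gaussian.
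By Bessel's inequality, its variance is at most $\E_\rho\phi_{h,l}^2$. Hence
\[
\E_g\|Z\|_p^p\le p^{p/2}\sum_l\big(\E_\rho\phi_{h,l}^2\big)^{p/2}\le p^{p/2}\,\E_\rho\|\phi_h\|_p^p\le p^{p/2}.
\]
Thus $\E_g\|Z\|_p\le\sqrt p$, which proves (a).
For (b), take a dense sequence in the range of $v$ and round $v(z)$ to the nearest of its first $n$ elements.
Apply (a), and let $n\to\infty$ by dominated convergence.
\end{proof}

\subsection{A single stage}

Fix a stage $h$.
Below, $t$ ranges over its first pass and $t'$ over its second pass.
Let $\Lambda=\avg_t\E_{\tilde\pi_t}2^{\lev_t(s_h,a_h)}$.

\begin{theorem}\label{thm:stage}
Suppose that $\avg_t\cost_t(\pi^\star)\le\Delta$ and $\avg_{t'}\cost_{t'}(\pi^\star)\le\Delta$.
Let $\bar\pi$ be a truncation of $\pi^\star$ on layers $1,\dots,h$ that is covered at every layer $k<h$. Then:
\begin{enumerate}[nosep,label=(\roman*)]
\item $\Lambda\le3A\kappa$ and $\avg_t\cost_t(\tilde\pi_t)\le7\Delta$;
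\item $\bar\pi$ can be extended to layer $h+1$ so that it is covered there, and stops there with total probability at most $8\iota A\zeta$.
\end{enumerate}
\end{theorem}

The proof uses three lemmas that are stated in Section~\ref{sec:deferred}.

\begin{proof}
\emph{Step 1: the levels are small under our own policies.}
Let $F_{t,j}$ be the expectation of the payoff \eqref{eq:payoff} given the history before round $t$.
Consider $\sum_{j<J}F_{t,j}(G_{t,j})$.
The first terms of the payoffs add up to $\E_{\rho_{h-1}}\ip{\phi_{h-1}(s,a)}{v(s')}$, where
\[
v(s')=\sum_{a'}\sum_{j<J}\ind{\lev_t(s',a')=j}\,G_{t,j}\phi_h(s',a') .
\]
By \eqref{eq:lev} we have $|v(s')|_{h-1}\le A\tau$.
So \eqref{eq:cov} and Lemma~\ref{lem:posterior} bound this expectation by $A\tau\kappa=JA\zeta$.
For the second terms, note that $|G_{t,j}\phi_h|_{h-1}>\tau$ whenever $j<\lev_t$. Therefore
\[
\sum_{j<J}F_{t,j}(G_{t,j})\le JA\zeta-\tau\,\E_{\tilde\pi_t}\big[2^{\lev_t(s_h,a_h)}-1\big].
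\]
By \eqref{eq:params} and \eqref{eq:norms}, the payoff of learner $j$ is Lipschitz in $|\cdot|_{h-1}$ with constant $A/\gamma+2^j\le2A/\gamma$.
Lemma~\ref{lem:ftrl} and concavity bound its average regret on the functions $F_{t,j}$ by
\[
17\iota\cdot BD\cdot\frac{2A}{\gamma}\cdot\frac{\sqrt p}{K}\le6ABD\gamma\le A\zeta .
\]
It follows that, simultaneously for all matrices $G_0,\dots,G_{J-1}$ with $|G_j|_{h-1}\le BD$,
\begin{equation}\label{eq:key}
\sum_{j<J}\avg_tF_{t,j}(G_j)+\tau(\Lambda-1)\le2JA\zeta .
\end{equation}
Taking all $G_j=0$ gives $\Lambda\le1+2A\kappa\le3A\kappa$.

\medskip\noindent
\emph{Step 2: the levels are small under the comparator.}
Let $U^b(\pi)$ be the value of a stopping policy $\pi$ under the rewards $y^b$.
The policy $\tilde\pi_t$ pays the same gaps as $\pi^b$, and collects at least as much bonus.
By Lemma~\ref{lem:planner}, every stopping policy $\pi$ that is covered at all layers $k<h$ thus satisfies
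\begin{equation}\label{eq:plan}
\avg_bU^b(\pi)\le\zeta+\frac{\Lambda}{L}-\frac\zeta\Delta\avg_t\cost_t(\tilde\pi_t).
\end{equation}
The policy that stops immediately is covered and has value zero.
Since $\Lambda/L\le6\zeta$ by \eqref{eq:params}, this gives $\avg_t\cost_t(\tilde\pi_t)\le7\Delta$, proving (i).

Next, for $0\le j\le J$ define
\[
\alpha_j(s,a)=\avg_t\ind{\lev_t(s,a)=j},\qquad m_j=\int\alpha_j\,d\mu_h^{\bar\pi}.
\]
Truncation does not increase the cost, so $\avg_bU^b(\bar\pi)\ge\sum_j2^jm_j/L-\zeta$.
Then \eqref{eq:plan} yields
\begin{equation}\label{eq:levels}
\sum_{j\le J}2^jm_j\le\Lambda+2L\zeta\le5A\kappa,\qquad\text{and in particular}\quad m_J\le10\zeta .
\end{equation}

\medskip\noindent
\emph{Step 3: a low level certifies that the next state is explored.}
Define measures on the states of layer $h+1$ by
\[
\omega_j(E)=\int\alpha_j\,P_h(E\mid\cdot)\,d\mu_h^{\bar\pi},\qquad
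\nu_j(E)=\avg_t\mathbb P_{\tilde\pi_t}\big(\lev_t(s_h,a_h)>j,\ s_{h+1}\in E\big).
\]
The measure $\omega_j$ has mass $m_j$, and $\xi^{\bar\pi}_{h+1}=\sum_{j\le J}\omega_j$.
Let $w$ be the density of $\mu^{\bar\pi}_{h-1}$ with respect to $\rho_{h-1}$, and let $v^\star$ be the vector that Lemma~\ref{lem:weights} associates with $w$.

Take any measurable sets $E_0,\dots,E_{J-1}$.
Write $P_h(E_j\mid\cdot)=\ip{\phi_h}{u_j}$ with $\|u_j\|_q\le B$, and let $G_j=v^\star u_j^\top$.
Then $|G_j|_{h-1}\le BD$ and $G_j\phi_h=P_h(E_j\mid\cdot)\,v^\star$.
Put $f_j(s')=\sum_{a'}\alpha_j(s',a')P_h(E_j\mid s',a')$.
As $f_j\in[0,A]$, the function $P_{h-1}f_j$ has a parameter of norm at most $AB$. Hence
\begin{align*}
\avg_tF_{t,j}(G_j)&=\E_{\rho_{h-1}}\big[\ip{\phi_{h-1}}{v^\star}f_j(s')\big]-2^j|v^\star|_{h-1}\,\nu_j(E_j)\\
&\ge\E_{\rho_{h-1}}\big[w\,f_j(s')\big]-2ABD\gamma-2^jD\,\nu_j(E_j)\tag{Lemma \ref{lem:weights}}\\
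&\ge\omega_j(E_j)-2^jD\,\nu_j(E_j)-A\zeta ,
\end{align*}
where the last step uses $\E_{\rho_{h-1}}[wf_j(s')]=\int f_j\,d\xi_h^{\bar\pi}\ge\omega_j(E_j)$.
Substituting into \eqref{eq:key}, and using $\Lambda\ge1$, we get
\[
\sum_{j<J}\big(\omega_j(E_j)-2^jD\,\nu_j(E_j)\big)\le3JA\zeta .
\]
Let $\omega_j'$ be the minimum of the measures $\omega_j$ and $2^jD\nu_j$.
Choosing $E_j$ as the positive set of $\omega_j-2^jD\nu_j$ shows that $\sum_{j<J}(\omega_j-\omega_j')$ has mass at most $3JA\zeta$.

We extend $\bar\pi$ by letting it continue at layer $h+1$ with probability $d\big(\sum_{j<J}\omega'_j\big)/d\xi_{h+1}^{\bar\pi}$.
By \eqref{eq:levels}, it stops at this layer with total probability at most $3JA\zeta+10\zeta\le8\iota A\zeta$.

\medskip\noindent
\emph{Step 4: the actions are explored.}
Let $\bar c=\avg_{t'}c_{t',h+1}$.
The probability \eqref{eq:igw} is increasing in $\ell$ and convex in the gap.
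By Jensen's inequality, for every $j<J$,
\[
\rho_{h+1}(ds,a)\ge\nu_j(ds)\cdot\frac1A\cdot\frac{2^j\Delta}{2^j\Delta+\bar c(s,a)} .
\]
We have $\mu^{\bar\pi}_{h+1}=\sum_{j<J}\lambda_j$, where $\lambda_j(ds,a)=\omega_j'(ds)\,\pi^\star_{h+1}(a\mid s)$.
Since $\omega_j'\le2^jD\nu_j$, the measure $\lambda_j$ has a density $w_j\le AD(2^j+\bar c/\Delta)$ with respect to $\rho_{h+1}$.
Also, $\sum_j\int\bar c\,d\lambda_j\le\avg_{t'}\cost_{t'}(\pi^\star)\le\Delta$.
Together with \eqref{eq:levels}, this gives
\[
\E_{\rho_{h+1}}\Big(\sum_{j<J}w_j\Big)^2\le J\sum_{j<J}\int w_j\,d\lambda_j\le JAD\,(5A\kappa+1)\le6\iota A^2\kappa D=D^2 .\qedhere
\]
\end{proof}

The last display explains why the coverage constant does not grow with $h$.
A second moment of $D^2$ at earlier layers leads to a bound that is only linear in $D$ at the new layer.

\subsection{Deferred details}\label{sec:deferred}

The first lemma replaces a density by a linear function of the features (see proof in Appendix~\ref{app:side}).

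\begin{lemma}\label{lem:weights}
With probability at least $1-2^{-\iota}$ over the samples that define $|\cdot|_k$,
\begin{equation}\label{eq:cov}
\E_{\rho_k}\ip{\phi_k}{v}^2\le|v|_k^2\le\E_{\rho_k}\ip{\phi_k}{v}^2+2\gamma^2\|v\|_q^2\qquad\text{for all }v .
\end{equation}
On this event, for every $w$ with $\E_{\rho_k}w^2\le D^2$ there is a vector $v^\star$ such that $|v^\star|_k\le D$ and $\|\E_{\rho_k}[(w-\ip{\phi_k}{v^\star})\phi_k]\|_p\le2D\gamma$.
\end{lemma}

The second is a standard regret bound for stochastic gradients (see proof in Appendix~\ref{app:tech}).
It holds for all comparators at once, which matters because ours depend on the data.
Here $|\cdot|_*$ is the dual norm, and $\E_i$ conditions on everything that precedes the samples used for $\hat g_i$.

\begin{lemma}\label{lem:ftrl}
Run $\mathrm{FTRL}(|\cdot|,R,M,n)$ with one of the data norms.
Suppose that $\E_i|\hat g_i|_*^2\le M^2$ and $|\hat g_i|_*\le M\sqrt n$.
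Then with probability at least $1-3\cdot2^{-\iota}$,
\[
\sup_{|x|\le R}\ \frac1n\sum_{i=1}^n\ip{\E_i\hat g_i}{x-x_i}\le17\iota RM\sqrt{p/n}.
\]
\end{lemma}

The third is the guarantee of the planner (see proof in Appendix~\ref{app:planner}).

\begin{lemma}\label{lem:planner}
Suppose that \eqref{eq:cov} holds for all $k<h$.
With probability at least $1-(h-1)(2K+3)2^{-\iota}$, every stopping policy $\pi$ that is covered at all layers $k<h$ satisfies $\avg_b[U^b(\pi)-U^b(\pi^b)]\le\zeta$.
\end{lemma}

\subsection{From a single stage to the regret bound}

Applying Theorem~\ref{thm:stage} to each stage gives a truncation of $\pi^\star$ that is covered at all layers and rarely stops.
The critics of the next epoch are fitted on these data, so their Bellman error under $\pi^\star$ is small.
Their error under the policies that we play is small on average, by a potential argument.
Together, these facts give $\pi^\star$ a small cost, and bound the regret of each policy we play in terms of its cost.
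The stopping probability in Theorem~\ref{thm:stage} does not involve $\Delta$, so errors do not compound across epochs either.
An epoch then has about $H^2K^2$ episodes, with average regret of order $K^{-1/2}$.

\appendix

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

\begin{theorem}[explicit form of the bound in Theorem~\ref{thm:main}]\label{thm:full}
With probability at least $1-\delta$,
\[
\mathrm{regret}_T=O\big(A^4B^5H^{7/2}p^2\iota^{7/2}\,T^{3/4}\big).
\]
\end{theorem}

\paragraph{Structure.}
Appendix~\ref{app:prelim} states the guarantee of the critic and defines the good event.
Appendix~\ref{app:decomp} proves the theorem.
Appendices~\ref{app:planner} and~\ref{app:critic} analyze the planner and the critic.

\subsection{Preliminaries}\label{app:prelim}

\paragraph{Epoch lengths.}
Stage $h$ takes $(2h+5)K^2$ episodes.
An epoch thus takes $(H^2+4H-11)K^2$ episodes, a number between $H^2K^2$ and $2H^2K^2$.
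At most $4H^2K^2$ episodes have been played by its end.

Suppose that $T$ is smaller than the length $N_1$ of the first epoch.
Then $\mathrm{regret}_T\le T\le N_1^{1/4}T^{3/4}$, and $N_1^{1/4}=O(A^2B^3H^{3/2}p\,\iota^{5/2})$, so the theorem holds.
Otherwise, we let the algorithm finish its last epoch, which can only increase the regret.
The extended run has at most $5T$ episodes.
In particular $H^2K^2\le5T$ in every epoch, and $J\le\iota$ by \eqref{eq:params}.

\paragraph{Bellman errors.}
Define
\[
e_{t,h}=\hat Q_{t,h}-r_h-P_h\hat V_{t,h+1}\in[-1,1],\qquad \err_t(\pi)=\sum_h\E_\pi|e_{t,h}(s_h,a_h)| ,
\]
where the term $P_h\hat V_{t,h+1}$ is zero for $h=H$.
Telescoping gives $\hat V_{t,1}(s_1)-V^\pi=\cost_t(\pi)+\sum_h\E_\pi e_{t,h}$.
Hence, for any two policies that do not stop,
\begin{equation}\label{eq:diff}
V^\pi-V^{\pi'}\le\cost_t(\pi')-\cost_t(\pi)+\err_t(\pi)+\err_t(\pi') .
\end{equation}
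Let $t(i)$ be the round of episode $i$, and let $n_t$ be the number of episodes before round $t$.

\begin{lemma}[Critic]\label{lem:critic}
There is an absolute constant $C\ge18$ such that, for $\beta=CA^2\kappa^2\iota^3$, the following hold with probability at least $1-5TH2^{-\iota}$:
\begin{enumerate}[nosep,label=(\alph*)]
\item $\sum_{i\le n_t}\E_{\pi_i}e_{t,h}^2\le\beta\sqrt{n_t}$ for all $t$ and $h$;
\item $\sum_{i\le n}\err_{t(i)}(\pi_i)\le H\beta n^{3/4}$ for all $n$.
\end{enumerate}
\end{lemma}

\paragraph{The good event.}
In stage $h$, Lemmas~\ref{lem:weights}--\ref{lem:planner} fail with probability at most $(1+3J+(h-1)(2K+3))2^{-\iota}$, given that no failure occurred earlier.
Since $K\ge2$ and $J\le K$, this is at most $2^{-\iota}$ times the number of episodes in the stage.
Together with Lemma~\ref{lem:critic}, the total failure probability is at most $10TH2^{-\iota}\le\delta$.
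The rest of the proof of the theorem is deterministic, on the event that no failure occurs.

\subsection{Regret decomposition}\label{app:decomp}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Fix an epoch.
We apply Lemma~\ref{lem:critic}(b) with $n\le4H^2K^2$, and use $\gamma\ge3/\sqrt K$ and $\zeta=1200\,\iota^2HB^2A^2\kappa\gamma$, to get
\begin{equation}\label{eq:onpolicy}
\frac1{K^2}\sum_{i\text{ in the epoch}}\err_{t(i)}(\pi_i)\le\beta H^3\gamma\le C\iota\kappa H^2\zeta\le\Delta/2 .
\end{equation}

\paragraph{The error under $\pi^\star$.}
We prove by induction over epochs that
\begin{equation}\label{eq:star}
\err_t(\pi^\star)\le\Delta/2\qquad\text{for every round $t$ of the epoch.}
\end{equation}
In the first epoch $\zeta>1/\sqrt2$, so $\Delta/2\ge H$ and the claim is trivial.

Suppose that \eqref{eq:star} holds in some epoch.
Applying \eqref{eq:diff} to $\pi^\star$ and $\gr_t$, whose cost is zero, gives
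\begin{equation}\label{eq:greedy}
\big(V^\star-V^{\gr_t}\big)+\cost_t(\pi^\star)\le\err_t(\pi^\star)+\err_t(\gr_t).
\end{equation}
Both terms on the left are nonnegative.
Each pass has $K^2$ rounds and plays $\gr_t$ in all of them.
By \eqref{eq:onpolicy} and \eqref{eq:star}, the right side thus averages to at most $\Delta$ over each pass.
This verifies the cost assumptions of Theorem~\ref{thm:stage}.
At layers $1$ and $2$, the policy $\pi^\star$ is covered with density $1$.
Applying Theorem~\ref{thm:stage} for $h=2,\dots,H-1$ yields a truncation $\bar\pi$ that is covered at all layers, and stops with probability at most $8\iota AH\zeta$.

Now let $K,\gamma,\zeta,\Delta$ refer to the next epoch, and let $t$ be one of its rounds.
In this notation, $\bar\pi$ stops with probability at most $8\sqrt2\,\iota AH\zeta\le12\iota AH\zeta$.
Each $\rho_h$ that covers it is an average over $K^2/4$ episodes played before round $t$.
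By Cauchy--Schwarz and Lemma~\ref{lem:critic}(a),
\[
\E_{\pi^\star}|e_{t,h}|\le12\iota AH\zeta+D\sqrt{\E_{\rho_h}e_{t,h}^2}\le12\iota AH\zeta+D\sqrt{8\beta H/K}\le(12+\sqrt C)\,\iota A\kappa H\zeta .
\]
Summing over $h$ gives \eqref{eq:star}, since $12+\sqrt C\le2C$.

\paragraph{The regret of an epoch.}
We divide the episodes into four types.
\begin{itemize}[leftmargin=*]
\item \emph{Greedy episodes.}
These come in groups of $K^2$.
By \eqref{eq:onpolicy}--\eqref{eq:greedy}, each group has average regret at most $\Delta$.

\item \emph{The policies $\tilde\pi_t$ and $\base$.}
By \eqref{eq:diff} and Theorem~\ref{thm:stage}(i),
\[
V^\star-V^{\base}=\avg_t\big(V^\star-V^{\tilde\pi_t}\big)\le\avg_t\big[\cost_t(\tilde\pi_t)+\err_t(\pi^\star)+\err_t(\tilde\pi_t)\big]\le8\Delta .
\]

\item \emph{The policies $\pi'_{t'}$.}
Such a policy agrees with $\base$ through layer $h$.
By \eqref{eq:igw}, its expected gap at layer $h+1$ is at most $\E[2^\ell]\Delta=\Lambda\Delta$, and its later gaps are zero.
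So $\cost_{t'}(\pi'_{t'})\le\cost_{t'}(\base)+3A\kappa\Delta$.
Both policies are played in round $t'$, so \eqref{eq:diff} and \eqref{eq:onpolicy} give
\[
\avg_{t'}\big(V^\star-V^{\pi'_{t'}}\big)\le8\Delta+3A\kappa\Delta+\Delta/2\le5A\kappa\Delta ,
\]
where we used $A\kappa\ge5$.

\item \emph{Samples from $\rho_k$.}
The regret of such an episode is the average regret of $\Pi_k$.
This is at most $5A\kappa\Delta$, by the first and third cases.
\end{itemize}
The regret of the epoch is therefore at most
\[
2H^2K^2\cdot5A\kappa\Delta=O\big(A^4B^5H^5p^2\iota^{7/2}K^{3/2}\big).
\]
Summing over the powers of two $K\le\sqrt{5T}/H$ completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:planner}}\label{app:planner}

We bound the average Lagrangian from above by the value of $\pi^b$, and from below by the value of $\pi$.

\paragraph{The choice of $\theta^b$.}
The value functions of $\pi^b$ under $y^b$ lie in $[-1,1]$.
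By linearity of the transitions, there is a feasible $\theta^\circ$ for which $Q_k^b(\cdot;\theta^\circ)$ are the true action-value functions of $\pi^b$.
For this choice, each residual in $\cL^b$ has conditional mean zero, so $\cL^b(v^b,\theta^\circ)=U^b(\pi^b)$.

Let $\nabla_k$ be the gradient of $\cL^b(v^b,\cdot)$ with respect to $\theta_k$, and let $\hat\nabla_k$ be its empirical version.
Apart from a known term, $\hat\nabla_k$ consists of at most two averages of $K$ i.i.d.\ vectors.
These have the form $\ip{\phi_{k'}}{v^b_{k'}}x$, with $k'\in\{k-1,k\}$ and $\|x\|_p\le1$.
By \eqref{eq:cov} their second moment is at most $D^2$, and their norm is at most $D/\gamma\le D\sqrt K$.
Lemma~\ref{lem:conc} then gives $\|\nabla_k-\hat\nabla_k\|_p\le12\iota D\gamma$, except with probability $2\cdot2^{-\iota}$.
Since $\theta^b$ minimizes the empirical version,
\begin{equation}\label{eq:theta}
\cL^b(v^b,\theta^b)-U^b(\pi^b)\le\sum_{k<h}\ip{\nabla_k-\hat\nabla_k}{\theta_k^b-\theta_k^\circ}\le24\iota HBD\gamma .
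\end{equation}

\paragraph{The choice of $v^b$.}
From now on, $Q_k^b$ and $V_k^b$ are evaluated at $\theta^b$. Both are bounded by $2B$ in absolute value.
The residual $z=V^b_{k+1}(s')-\ip{\phi_k}{\theta^b_k}$ satisfies $|z|\le3B$.
Learner $k$ receives an average $\hat g$ of $K$ independent copies of $z\phi_k$.
By \eqref{eq:cov}, its mean $g$ satisfies $|g|_*\le3B$.
By \eqref{eq:norms} we have $|\cdot|_*\le\|\cdot\|_p/\gamma$.
So $|\hat g|_*\le3B\sqrt K$, and \eqref{eq:type} gives $\E|\hat g-g|_*^2\le36B^2p/(K\gamma^2)\le36B^2$.
Thus Lemma~\ref{lem:ftrl} applies with $M=9B$.
For all $v$ with $\max_k|v_k|_k\le D$, it gives
\begin{equation}\label{eq:v}
\avg_b\big[\cL^b(v,\theta^b)-\cL^b(v^b,\theta^b)\big]\le153\iota HBD\gamma .
\end{equation}

\paragraph{The comparator.}
Let $\pi$ be covered at the layers $k<h$, with densities $w_k$.
Let $v_k^\star$ be the corresponding vectors from Lemma~\ref{lem:weights}.
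The conditional mean of $z$ given $(s,a)$ is linear in $\phi_k$, with a parameter of norm at most $2B^2+B\le3B^2$.
Replacing $\ip{\phi_k}{v_k^\star}$ by $w_k$ in $\cL^b$ thus changes each term by at most $6B^2D\gamma$.
Using $Q_h^b=y_h^b$, we obtain
\begin{align*}
\cL^b(v^\star,\theta^b)+6HB^2D\gamma&\ge V_1^b(s_1)+\sum_{k<h}\Big(\int V_{k+1}^b\,d\xi^\pi_{k+1}-\int(Q_k^b-y_k^b)\,d\mu_k^\pi\Big)\\
&=U^b(\pi)-\sum_{k\le h}\int\sum_a\big(\pi_k(a\mid s)-\pi_k^b(a\mid s)\big)Q_k^b(s,a)\,\xi_k^\pi(ds).
\end{align*}
At each state, $\pi^b_k$ is exponential weights over $A+1$ experts with payoffs in $[-2B,2B]$, where the extra expert stops and has payoff zero.
Its regret over $K$ steps is at most $4B\sqrt{K\ln(A+1)/2}$ \cite[Theorem 2.2]{CL}.
Each integrand therefore averages over $b$ to at most $3BD\gamma$.
Combining this with \eqref{eq:theta} and \eqref{eq:v},
\[
\avg_b\big[U^b(\pi)-U^b(\pi^b)\big]\le(24+153+6+3)\,\iota HB^2D\gamma\le\zeta .
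\]
The failure probability is at most $(2K+3)2^{-\iota}$ for each $k<h$. \qed

\subsection{Proof of Lemma~\ref{lem:critic}}\label{app:critic}

\paragraph{Part (a).}
We use two results from \cite[Section 3 and Lemma 4]{RST} on the sequential Rademacher complexity $\mathfrak R_n(\mathcal G)=\sup_{\mathbf z}\E\sup_{g\in\mathcal G}\frac1n\sum_i\epsilon_ig(\mathbf z_i(\epsilon_1,\dots,\epsilon_{i-1}))$, where the $\epsilon_i$ are independent signs.
\begin{itemize}[leftmargin=*]
\item For any process $Z_1,\dots,Z_n$, we have $\E\sup_{g\in\mathcal G}\frac1n\sum_i\big(\E[g(Z_i)\mid\text{past}]-g(Z_i)\big)\le2\mathfrak R_n(\mathcal G)$.
\item Let $\mathcal G_1,\dots,\mathcal G_m$ be $[-1,1]$-valued classes with $\mathfrak R_n(\mathcal G_j)\ge1/n$, and let $\Phi(\cdot,z)$ be $L_0$-Lipschitz in $\|\cdot\|_\infty$ for every $z$.
Then the functions $z\mapsto\Phi((g_1(z),\dots,g_m(z)),z)$, with $g_j\in\mathcal G_j$, have complexity at most $8L_0\big(1+4\sqrt2\log^{3/2}(en^2)\big)\sum_j\mathfrak R_n(\mathcal G_j)$.
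\end{itemize}
The functionals $\ip{\cdot}{\theta}$ with $\|\theta\|_q\le1$, on the unit ball of $\ell_p$, have complexity between $1/n$ and $\sqrt{p/n}$.
The lower bound comes from a constant $\mathbf z$, and the upper bound from \eqref{eq:type}.

Fix $h$.
For $\|\theta\|_q,\|\theta'\|_q\le2B$, let $V_{\theta'}$ be the clipped value function that $\theta'$ defines at layer $h+1$ (zero if $h=H$), and let
\[
g_{\theta,\theta'}=\big(\ip{\phi_h(s_h,a_h)}{\theta}-R_h-V_{\theta'}(s_{h+1})\big)^2\in[0,9B^2].
\]
This is a $24B^2$-Lipschitz function of at most $A+1$ functionals of the above kind.
Let $X_n$ be the supremum over $\theta,\theta'$ of $|\sum_{i\le n}(g_{\theta,\theta'}(\text{episode }i)-\E_{\pi_i}g_{\theta,\theta'})|$.
The two results, applied to $\pm g_{\theta,\theta'}$, give $\E X_n=O(AB^2\iota^{3/2}\sqrt{pn})$.
The same bound holds conditionally for every suffix of the sum.
Lemma~\ref{lem:tail} with the supremum norm gives $X_n=O(AB^2\iota^{5/2}\sqrt{pn})$, except with probability $2^{-\iota}$.
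We take a union bound over $h$ and $n\le5T$.

Now let $\theta'=\hat\theta_{t,h+1}$, and write $r_h+P_h\hat V_{t,h+1}=\ip{\phi_h}{\theta^\circ}$ with $\|\theta^\circ\|_q\le2B$.
This function takes values in the clipping interval, so $|e_{t,h}|\le|\ip{\phi_h}{\hat\theta_{t,h}-\theta^\circ}|$.
By the near-optimality of $\hat\theta_{t,h}$,
\[
\sum_{i\le n_t}\E_{\pi_i}e_{t,h}^2\le\sum_{i\le n_t}\E_{\pi_i}\big[g_{\hat\theta_{t,h},\theta'}-g_{\theta^\circ,\theta'}\big]\le2X_{n_t}+1 .
\]
For $n_t\ge1$ and a large enough absolute constant $C$, this is at most $\beta\sqrt{n_t}$. The case $n_t=0$ is trivial.

\paragraph{Part (b).}
Fix $n$ and $h$.
By Lemma~\ref{lem:cover}, there is a measure $\nu$ of mass $A^2\kappa^2$ with $\mu_h^{\pi_i}\le\nu$ for all $i\le n$.
Let $x_t\in[0,3]$ be the sum of the densities $d\mu_h^{\pi_i}/d\nu$ over the episodes $i\le n$ of round $t$, and let $N_t=1+\sum_{t'<t}x_{t'}$.
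Since $u\le3\ln(1+u)$ on $[0,3]$, we have pointwise
\[
\sum_t\frac{x_t^2}{N_t}\le3\sum_t\frac{x_t}{N_t}\le9\ln(n+1)\le9\iota .
\]
By part (a), $\int N_te_{t,h}^2\,d\nu\le A^2\kappa^2+\beta\sqrt n\le2\beta\sqrt n$ for each of the at most $n$ rounds involved.
Cauchy--Schwarz and $C\ge18$ give
\[
\sum_t\int x_t|e_{t,h}|\,d\nu\le\sqrt{9\iota A^2\kappa^2\cdot2\beta n^{3/2}}\le\beta n^{3/4}.
\]
Summing over $h$ concludes the proof. \qed

\section{Proofs of Side Lemmas}\label{app:side}

\begin{lemma}[Coverability]\label{lem:cover}
For any policies $\pi_1,\dots,\pi_n$ and any $h$, there is a measure $\nu$ of mass $A^2\kappa^2$ such that $\mu_h^{\pi_i}\le\nu$ for all $i$.
\end{lemma}

\begin{proof}
It suffices to find such a measure with mass at most $A^2\kappa^2$, and scale it up.
For $h=1$, take the law of $s_1$ times the counting measure on actions.

Given $\nu$ at layer $h$, let $\rho=\nu/(A^2\kappa^2)$ and $w_i=d\mu_h^{\pi_i}/d\rho$.
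Then $w_i\le A^2\kappa^2$ and $\E_\rho w_i=1$, so $\E_\rho w_i^2\le A^2\kappa^2$.
Let $i(s')$ select the measure $\xi_{h+1}^{\pi_i}$ with the largest density at $s'$, relative to the sum of these measures.
Their maximum has mass $\E\,w_{i(s')}(s,a)$, which is at most $A\kappa^2$ by Lemma~\ref{lem:posterior}(a).
Multiplying this maximum by the counting measure on actions proves the claim for $h+1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Let $X=\hat\E_k\phi_k\phi_k^\top-\E_{\rho_k}\phi_k\phi_k^\top$.
Since $\|\phi_k\phi_k^\top\|_p\le1$, Lemma~\ref{lem:conc} gives $\|X\|_p\le6\iota\sqrt p/K\le\gamma^2$.
Then $|v^\top Xv|\le\|X\|_p\|vv^\top\|_q\le\gamma^2\|v\|_q^2$, which proves \eqref{eq:cov}.

Let $v^\star$ minimize $\E_{\rho_k}(w-\ip{\phi_k}{v})^2+2\gamma^2\|v\|_q^2$, and put $z=\E_{\rho_k}[(w-\ip{\phi_k}{v^\star})\phi_k]$.
First-order optimality says that $z$ is $\gamma^2$ times the gradient of $\|\cdot\|_q^2$ at $v^\star$.
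Thus $\|z\|_p=2\gamma^2\|v^\star\|_q$ and $\ip{z}{v^\star}=2\gamma^2\|v^\star\|_q^2$.
The latter identity gives
\[
Y:=\E_{\rho_k}\ip{\phi_k}{v^\star}^2+2\gamma^2\|v^\star\|_q^2=\E_{\rho_k}\big[w\ip{\phi_k}{v^\star}\big]\le D\sqrt Y .
\]
Hence $|v^\star|_k^2\le Y\le D^2$, and $\|z\|_p\le\sqrt2\,\gamma\sqrt Y\le2D\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\alpha=\sqrt B\,T^{-1/4}/7\le1/7$, and let $N$ be the largest power of two with $N\le B^2/(16\alpha^2)$.
Let $W$ be an $N\times N$ Hadamard matrix with rows $W_s\in\{\pm1\}^N$.
The state is uniform on $[N]$, and
\[
\phi(s,1)=\tfrac12(1,0),\qquad\phi(s,2)=\tfrac12(1,N^{-1/p}W_s).
\]
Then $\|\phi\|_p\le1$ and $d=N+1\le4B\sqrt T$.
For a uniformly random $\sigma\in\{\pm1\}^N$, let $\theta=(1,\,2\alpha N^{1/p-1}W^\top\sigma)$.
The rewards are Bernoulli with means $\ip{\phi}{\theta}$, which equal $\frac12$ for action $1$ and $\frac12+\alpha\sigma_s$ for action $2$.
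Since $\|W^\top\sigma\|_q\le N^{1/q-1/2}\|W^\top\sigma\|_2=N^{1/q+1/2}$, we have $\|\theta\|_q\le1+2\alpha\sqrt N\le B$.

Flipping $\sigma_s$ affects only the rewards in state $s$.
The KL divergence between the two laws of the first $T$ episodes is therefore at most
\[
\frac TN\cdot\frac{4\alpha^2}{1/4-\alpha^2}\le\frac{32\alpha^2T}{B^2}\cdot22\alpha^2=\frac{704}{2401}<\frac12 .
\]
By Pinsker's inequality, their total variation distance is at most $1/2$.
So, on average over $\sigma$, the computed policy plays the worse action at $s$ with probability at least $1/4$.
Its expected suboptimality is thus at least $\alpha/4$.
\end{proof}

\section{Technical Lemmas and Proofs}\label{app:tech}

\subsection{Geometry of the norms}

Call a seminorm $|\cdot|$ \emph{admissible} if $\frac12|\cdot|^2$ is $(1/p)$-strongly convex with respect to $|\cdot|$.
In any $L_q$ space with $1<q\le2$, the function $\frac12\|\cdot\|_q^2$ is $(q-1)$-strongly convex \cite{BCL}, and $q-1\ge1/p$.
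Hence $x\mapsto\|\Psi x\|_{L_q}$ is admissible for every linear map $\Psi$.

Gaussian variables embed $\ell_2$ isometrically in $L_q$.
So each data norm is of the form $(|x|_{\mathrm a}^2+|x|_{\mathrm b}^2)^{1/2}$ for two seminorms of this kind.
Adding their strong convexity inequalities shows that the data norms are admissible.

If $|\cdot|$ is an admissible norm, then $\frac12|\cdot|_*^2$ is $p$-smooth, by the duality between strong convexity and smoothness \cite{KST}.
Applying smoothness one term at a time, any martingale differences $X_i$ satisfy
\begin{equation}\label{eq:type}
\E\Big|\sum_iX_i\Big|_*^2\le p\sum_i\E|X_i|_*^2 .
\end{equation}
This applies in particular to $\|\cdot\|_p$ and to scalars.

\subsection{Concentration of measure}

\begin{lemma}\label{lem:tail}
Let $X_1,\dots,X_n$ be random vectors adapted to $(\cF_i)$, with $\|X_i\|\le b$, and let $S_{k,m}=\sum_{k<i\le m}X_i$.
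Suppose that for every $k$, the process $m\mapsto\|S_{k,m}\|$ is a submartingale, and $\E[\|S_{k,n}\|\mid\cF_k]\le M$.
Then $\|S_{0,n}\|\le\iota(2M+b)$ with probability at least $1-2^{-\iota}$.
\end{lemma}

The submartingale condition holds for martingale differences and for nonnegative scalars.

\begin{proof}
Let $k_0=0$, and let $k_{j+1}$ be the first $m\in(k_j,n]$ with $\|S_{k_j,m}\|>2M$, or $\infty$ if there is none.
By Doob's maximal inequality, $\mathbb P(k_{j+1}<\infty\mid\cF_{k_j})\le1/2$ on the event $k_j<\infty$.
So $k_\iota=\infty$ with probability at least $1-2^{-\iota}$.
In that case $S_{0,n}$ is a sum of at most $\iota$ pieces, each of norm at most $2M+b$.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $|\cdot|$ be an admissible norm, and let $X_1,\dots,X_n$ be adapted, with $\E[|X_i|_*^2\mid\cF_{i-1}]\le M^2$ and $|X_i|_*\le M\sqrt n$.
With probability at least $1-2^{-\iota}$,
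\[
\Big|\sum_{i=1}^n\big(X_i-\E[X_i\mid\cF_{i-1}]\big)\Big|_*\le6\iota M\sqrt{pn}.
\]
\end{lemma}

\begin{proof}
The centered terms have norm at most $2M\sqrt n$, and conditional second moment at most $4M^2$.
By \eqref{eq:type}, every suffix of their sum has conditional expected norm at most $2M\sqrt{pn}$.
Now apply Lemma~\ref{lem:tail}.
\end{proof}

\subsection{Follow-the-regularized-leader}

\begin{proof}[Proof of Lemma~\ref{lem:ftrl}]
Write $g_i=\E_i\hat g_i$. For any $x$ with $|x|\le R$,
\[
\sum_i\ip{g_i}{x-x_i}=\sum_i\ip{\hat g_i}{x-x_i^\circ}+\Big\langle\sum_i(g_i-\hat g_i),x\Big\rangle+\sum_i\ip{\hat g_i-g_i}{x_i^\circ}+\sum_i\ip{g_i}{x_i^\circ-x_i}.
\]
The regularizer is $(1/p)$-strongly convex, so the first term is at most $R^2/(2\eta)+\eta p\sum_i|\hat g_i|_*^2$ \cite[Theorem 2.11]{SS}.
Lemma~\ref{lem:tail} gives $\sum_i|\hat g_i|_*^2\le3\iota nM^2$, so this term is at most $(\frac12+3\iota)RM\sqrt{pn}$.
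Lemma~\ref{lem:conc}, applied to $\hat g_i$ and to the scalars $\ip{\hat g_i}{x_i^\circ}$, bounds each of the next two terms by $6\iota RM\sqrt{pn}$.
The last term is at most $RM\sqrt n$.
None of the three events depends on $x$, and the four bounds sum to at most $17\iota RM\sqrt{pn}$.
\end{proof}

\end{document}
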